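\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[round]{natbib}

\newcommand{\E}{\mathsf{E}}
\newcommand{\IER}{\mathsf{IER}}
\newcommand{\Gr}{\mathsf{Graphon}}
\newcommand{\dc}{\delta_\square}
\newcommand{\dl}{\delta_{\mathrm{lab}}}
\newcommand{\io}{{\infty\to1}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\sgn}{\operatorname{sign}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{assumption}{Assumption}
\newtheorem{example}{Example}
\newtheorem*{problem}{Problem}

\title{Two-Sample Tests for Large Random Graphs\\ and the Complexity of the Cut Distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
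Two networks on unrelated vertex sets are observed, once each. The task is to decide whether the models behind them are within cut distance $\epsilon$, or further apart than $\rho$. We make no assumption of smoothness, low rank or block structure.
Our main result determines the complexity of the cut distance: it can be computed to additive error $\eta$ in time $2^{O(\eta^{-4})}\poly(n)$, and the exponent $4$ is optimal under the Satisfiability Hypothesis, a worst-case assumption on 3SAT.
As a consequence, the smallest gap $\rho-\epsilon$ that polynomial-time tests resolve on dense graphs is $(\log n)^{-1/4+o(1)}$ under this hypothesis.
In contrast, the minimax gap is of order $(\log n)^{-1/2}$ for graphons and $n^{-1/2}$ for graphs with independent edges. We also treat sparse graphs.
\end{abstract}

\section{Introduction}

Networks that one wishes to compare often have different vertices, and each is observed only once. \citet{GGCL17} gave a general formulation of this problem. One chooses a network statistic that concentrates in a metric space, and tests whether the two points of concentration are within distance $\epsilon$ or further apart than $\rho$. They showed that the resulting test is optimal or nearly so for triangle counts and for leading singular values. They also pointed out its cost: any difference that the chosen statistic misses goes undetected. Later theory has largely relied on a vertex correspondence \citep{GGCL20}, or on structure such as smooth graphons \citep{SVG22} and block models \citep{NPA24}. \citet{Dan26} studies which statistics detect which differences when there is no correspondence.

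There is a canonical way to avoid the choice. One may use the whole unlabelled graph as the statistic, and compare graphs in the cut distance. This metric is defined for graphs of different sizes, and along two sequences of dense graphs it tends to zero exactly when the differences of all subgraph densities do \citep{BCLSV08}. Random graphs concentrate in it, and the optimal rates of estimation are known \citep{KV19}. The obstacle is computation, since the distance is a minimum over alignments of a maximum over cuts. \citet{GG22} proved NP-hardness for bijective alignments. For the fractional alignments used here, \citet{BGG26} recently ruled out approximation factors below $17/16$. Testing, however, calls for a small \emph{additive} error $\eta$. The weak regularity lemma of \citet{FK99}, followed by a grid search over alignments, takes time doubly exponential in $\eta^{-2}$, and we know of no better published bound. In polynomial time this gives an error of order $(\log\log n)^{-1/2}$.

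In this paper we find how accurately networks can be compared in a given amount of time. We compute the cut distance in time $2^{O(\eta^{-4})}\poly(n)$, and show that an exponent below $4$ would give an algorithm for 3SAT on $m$ clauses with running time $2^{m^{1-\Omega(1)}}$. For graphs on $n$ vertices with edge probabilities at most $p$, we obtain the following orders for the smallest gap $\rho-\epsilon$ that a test can resolve.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|c|c}
 & all tests & polynomial-time tests\\ \hline
independent edges & $(np)^{-1/2}$ & $(np)^{-1/2}+(\log n)^{-1/4+o(1)}$\\
graphons & $(np)^{-1/2}+(\log n)^{-1/2}$ & $(np)^{-1/2}+(\log n)^{-1/4+o(1)}$
\end{tabular}
\end{center}
Only the logarithmic lower bounds in the last column are conditional. They rest on a worst-case hypothesis and apply to all algorithms, whereas computational limits in network inference are usually derived from average-case conjectures or for restricted procedures such as low-degree polynomials \citep{LG24}.

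Section~\ref{sec_stat} introduces the statistic and the approximation scheme, and Section~\ref{sec_test} turns them into a test. Section~\ref{sec_minimax} gives the minimax rates. The computational lower bounds, which are the main part of the work, are stated in Section~\ref{sec_comp}. All proofs are collected in Section~\ref{sec_proof}, and Section~\ref{sec_disc} describes what remains open.

\section{Network statistic}
\label{sec_stat}

We write $\log$ for the binary logarithm and $[k]=\{1,\dots,k\}$. The letters $c,C$ denote positive absolute constants that may change from line to line.

A \emph{kernel} is a bounded symmetric measurable function $D$ on $\Omega\times\Omega$, where $(\Omega,\pi)$ is a probability space. It acts as an integral operator on $L^2(\pi)$, with norm $\|D\|_\op$. Define
\[
\|D\|_\square=\sup_{f,g:\Omega\to[0,1]}|\langle f,Dg\rangle|,\qquad
\|D\|_\io=\sup_{f,g:\Omega\to[-1,1]}\langle f,Dg\rangle .
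\]
Then $\|D\|_\square\le\|D\|_\io\le\min\{4\|D\|_\square,\|D\|_\op\}$. If every row of $D$ has mean zero, then $\|D\|_\io=4\|D\|_\square$. A \emph{graphon} is a kernel with values in $[0,1]$. It is a \emph{step graphon} with $k$ steps if $|\Omega|=k$. Symmetric matrices, and in particular the adjacency matrix $A_G$ of a graph $G$, are viewed as kernels under the uniform measure.

For kernels $U,W$ on two spaces, put $(U\ominus W)((x,y),(x',y'))=U(x,x')-W(y,y')$. The \emph{cut distance} is the pseudometric
\[
\dc(U,W)=\inf_\pi\|U\ominus W\|_{\square},
\]
where $\pi$ ranges over the couplings of the two spaces, and the norm is taken under $\pi$ \citep[Chapter 8]{Lov12}.

We consider two classes of models. In both, a model $Q$ consists of a size $n$, a known scale $p\in[1/n,1]$ and an arbitrary unknown parameter $\mu(Q)$.

\begin{example}[$\IER$ class]
The parameter is a symmetric matrix $M\in[0,1]^{n\times n}$ with zero diagonal. Edges appear independently with probabilities $pM_{ij}$.
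\end{example}

\begin{example}[$\Gr$ class]
The parameter is a graphon $W$. Points $x_1,\dots,x_n$ are drawn independently from its space, and edges then appear independently with probabilities $pW(x_i,x_j)$.
\end{example}

The following standard fact says that the statistic $A_G/p$ meets the concentration assumption of \citet{GGCL17}.

\begin{lemma}[Concentration in cut distance]
\label{lem_conc}
Let $\sigma(Q)=6(np)^{-1/2}$ for the $\IER$ class, and $\sigma(Q)=6(np)^{-1/2}+C(\log n)^{-1/2}$ for the $\Gr$ class. If $G\sim Q$, then $\dc(A_G/p,\mu(Q))\le\sigma(Q)$ with probability $1-o_n(1)$, uniformly in $Q$.
\end{lemma}

To use the statistic, one has to evaluate the metric. Our first main result shows how quickly this can be done.

\begin{theorem}[Approximation scheme for the cut distance]
\label{thm_alg}
There is a deterministic algorithm that, given $\eta\in(0,1)$ and two graphs with at most $n$ vertices, computes their cut distance to within $\eta$ in time $2^{O(\eta^{-4})}\poly(n)$.
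\end{theorem}

Weak regularity reduces each graph to $2^{O(\eta^{-2})}$ steps. We show that it then suffices to guess $O(\eta^{-2})$ matched pairs of steps, after which the search over couplings becomes a linear program. Guessing a sample in order to linearise a quadratic objective is the idea behind the algorithm of \citet{AFK02} for edit distance. Here the sample must represent all cuts at once, which we ensure by a symmetrisation argument of the kind used by \citet{RV07}.

\section{Two-sample hypothesis testing}
\label{sec_test}

With this statistic, the problem of \citet{GGCL17} takes the following form.

\begin{problem}
Let $Q,Q'$ be models from one of the two classes, and let $0\le\epsilon<\rho$. Given independent graphs $G\sim Q$ and $G'\sim Q'$, test
\[
H_0:\ \dc(\mu(Q),\mu(Q'))\le\epsilon\qquad\text{against}\qquad H_1:\ \dc(\mu(Q),\mu(Q'))>\rho .
\]
\end{problem}

A test may be randomised, and it receives $\epsilon$, $\rho$ and the scales along with the graphs. Its \emph{risk} is its worst Type-I error plus its worst Type-II error. To state rates, we let both models have size $n$ and scale $p=p_n$. A test \emph{resolves the gap} $g_n$ if, for all large $n$, its risk is at most $1/3$ whenever $\rho-\epsilon\ge g_n$. In statements about running time, numerical inputs are rationals with $O(\log n)$ bits, and $p_n$ is computable in time $\poly(n)$.

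\subsection{A polynomial-time two-sample test}

Fix an integer $r\ge1$. We replace each rescaled adjacency matrix by a graphon with at most $4^{r^2}$ steps (Claim~\ref{cl_reg}), and let $T_r$ be an approximation of the cut distance between these two graphons (Claim~\ref{cl_lp} with $s=r^2$). The test rejects $H_0$ if $T_r>(\epsilon+\rho)/2$.

\begin{theorem}[Accuracy and running time of the test]
\label{thm_test}
Let $Q,Q'$ have sizes $n\le n'$ and scales $p,p'$, and suppose that $36r^2\le\min\{np,n'p'\}$. Then $T_r$ is computed in time $2^{O(r^4)}\poly(n')$, and
\[
|T_r-\dc(\mu(Q),\mu(Q'))|\le C/r+\sigma(Q)+\sigma(Q')
\]
with probability $1-o_n(1)$, uniformly in $Q,Q'$. Consequently, for both classes and every $a\in[1,2]$, a test with running time $2^{O((\log n)^a)}$ resolves the gap $C\big((np)^{-1/2}+(\log n)^{-a/4}\big)$.
\end{theorem}

The choice $a=1$ gives a polynomial-time test.

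\section{Minimax optimality}
\label{sec_minimax}

We next record what is possible with unlimited computation.

\begin{theorem}[Minimax gap]
\label{thm_minimax}
Let $g_n=(np)^{-1/2}$ for the $\IER$ class, and $g_n=(np)^{-1/2}+(\log n)^{-1/2}$ for the $\Gr$ class. Some test resolves the gap $Cg_n$. For $\epsilon=0$, $\rho\le cg_n$ and large $n$, every test has risk at least $3/4$.
\end{theorem}

These orders agree with the estimation rates of \citet{KV19}, and the term $(np)^{-1/2}$ comes from the two-community alternative used by \citet{GGCL17}. Thus the polynomial-time test is minimax optimal when $np=O(\sqrt{\log n})$. For the $\Gr$ class, the test with $a=2$ is minimax optimal at every density.

\section{Computational optimality}
\label{sec_comp}

Our lower bounds are unconditional reductions from 3SAT. We interpret them through the following hypothesis, whose deterministic form is due to \citet{SH90}.

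\begin{assumption}[Satisfiability Hypothesis]
\label{assum}
For no $\zeta>0$ does a bounded-error randomised algorithm decide 3SAT on $m$ clauses in time $2^{O(m^{1-\zeta})}$.
\end{assumption}

We do not use the stronger Exponential Time Hypothesis, a refutation of which was recently announced; see \citet{MIT26} on the two hypotheses. The following reduction is our second main result.

\begin{theorem}[Encoding 3SAT in the cut distance]
\label{thm_red}
There are rational constants $0<c_1<c_2$ and an algorithm with the following property. Given a 3SAT formula with $m$ clauses, it computes a power of four $N=m^{1/2+o(1)}$ and, in time $2^{O(N)}$, a list of pairs of step graphons such that
\begin{itemize}
\item if the formula is satisfiable, some pair has cut distance at most $c_1/\sqrt N$;
\item otherwise, every pair has cut distance at least $c_2/\sqrt N$.
\end{itemize}
\end{theorem}

At accuracy $\eta\asymp N^{-1/2}$, a single cut carries only about $N$ bits of information. The reduction nevertheless stores about $N^2$ bits in the coupling, and arranges for $O(N)$ competing cuts to read about $N$ bits each.

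\begin{corollary}[The exponent $4$ is optimal]
\label{cor_dist}
Let $2\le a<4$. If the cut distance of two graphs can be computed to within $\eta$ in time $2^{O(\eta^{-a})}\poly(n)$, then 3SAT can be decided in time $2^{m^{a/4+o(1)}}$, and Assumption~\ref{assum} fails.
\end{corollary}

\begin{corollary}[Optimal gap for a given running time]
\label{cor_test}
Let $1\le a<2$ and $a/4<b\le1/2$, and consider either class with any sequence $p_n$. If a test with running time $2^{O((\log n)^a)}$ resolves the gap $(\log n)^{-b}$, then 3SAT has a randomised algorithm with running time $2^{m^{a/(4b)+o(1)}}$, and Assumption~\ref{assum} fails.
\end{corollary}

Together with Theorems~\ref{thm_test} and~\ref{thm_minimax}, this proves the table in the introduction. It also identifies the exponent along the whole range from polynomial time to time $n^{O(\log n)}$. The existence of a computational barrier needs much less than Assumption~\ref{assum}: a polynomial-time minimax test for dense graphs would decide 3SAT in time $2^{m^{1/2+o(1)}}$.

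In Theorem~\ref{thm_red}, the ratio $c_2/c_1$ is close to one. The guarantee of \citet{GGCL17} concerns $\rho\ge7\epsilon$, so one may ask whether a large ratio removes the barrier. For the $\IER$ class it does not.

\begin{theorem}[Hardness at every fixed ratio]
\label{thm_ratio}
Fix $R>1$.
\begin{enumerate}
\item[(i)] It is NP-hard to approximate the cut distance of two graphs within a factor $R$.
\item[(ii)] Under Assumption~\ref{assum}, for no $b>1/2$ does a polynomial-time test for the $\IER$ class have risk at most $1/3$ for all large $n$ and all $\rho\ge\max\{R\epsilon,(\log n)^{-b}\}$.
\end{enumerate}
\end{theorem}

Part (i) raises the factor $17/16$ of \citet{BGG26} to an arbitrary constant.

\section{Proofs}
\label{sec_proof}

The results are proved in the order in which they were stated.

\subsection*{Proof of Lemma~\ref{lem_conc}}

Consider the $\IER$ class and fix $f,g\in\{\pm1\}^n$. The sum $\sum_{i<j}(f_ig_j+f_jg_i)((A_G)_{ij}-pM_{ij})$ has independent centred terms bounded by $2$, and variance at most $2n^2p$. Since $np\ge1$, Bernstein's inequality shows that it exceeds $6n\sqrt{np}$ with probability at most $e^{-3n}$. A union bound gives
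\begin{equation}
\label{eq_conc}
\|A_G/p-M\|_\io\le6(np)^{-1/2}\quad\text{with probability at least }1-e^{-n}.
\end{equation}
For the $\Gr$ class, apply this conditionally on the latent points, with $M_{ij}=W(x_i,x_j)$ for $i\ne j$. The second sampling lemma \citep[Lemma 10.16]{Lov12} states that $\dc(M,W)\le C(\log n)^{-1/2}$ with probability $1-o_n(1)$, uniformly in $W$. \qed

\subsection*{Proof of Theorem~\ref{thm_alg}}

We need two claims. The first is the weak regularity lemma in the bounded form of \citet{TTV09}, and we include its short proof.

\begin{claim}
\label{cl_reg}
Given a symmetric rational $n\times n$ matrix $A$ and an integer $r\ge1$, one can compute, in time polynomial in $r$ and the input length, a graphon $B$ with at most $4^{r^2}$ steps and the following property. If $M\in[0,1]^{n\times n}$ is symmetric and $\|A-M\|_\io\le1/r$, then $\dc(B,M)\le C/r$.
\end{claim}

\begin{claim}
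\label{cl_lp}
Let $U,W$ be graphons with at most $k$ steps and rational data, and let $s\ge1$ be an integer. Then $\dc(U,W)$ can be computed to within $16/\sqrt s$, in time $(2k)^{O(s)}$ times a polynomial in the input length.
\end{claim}

Take $r=\lceil C/\eta\rceil$. Apply Claim~\ref{cl_reg} to each adjacency matrix, with $M=A$, and then apply Claim~\ref{cl_lp} with $s=r^2$. This proves the theorem.

\begin{proof}[Proof of Claim~\ref{cl_reg}]
\citet{AN06} give a deterministic polynomial-time algorithm that finds, for any matrix $D$, sign vectors $f,g$ with $\langle f,Dg\rangle\ge c\|D\|_\io$. Start from $B=0$ and apply it to $D=A-B$. Stop if $\langle f,Dg\rangle\le2/r$. Otherwise put $S=(fg^T+gf^T)/2$, replace $B$ by $B+S/r$ clipped entrywise to $[0,1]$, and repeat. Allow at most $r^2$ updates. The final matrix is constant on products of atoms of at most $2r^2$ sign vectors, and we merge each atom into one step.

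Suppose that $M$ is as stated. At every update $\langle f,(M-B)g\rangle>1/r$, so the mean squared entry of $M-B$ drops by more than $2/r^2-1/r^2$. It is initially at most one. Hence the procedure ends by the stopping rule, and then $\|B-M\|_\io\le C/r$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl_lp}]
Let the two spaces be $(X,\alpha)$ and $(Y,\alpha')$, and put $Z=X\times Y$ and $D=U\ominus W$. For probability measures $\nu,\pi$ on $Z$, define
\[
\Lambda(\nu,\pi)=\max_{f,g:Z\to[0,1]}\Big|\sum_{z,z'}\nu(z)f(z)D(z,z')g(z')\pi(z')\Big| .
\]
Thus $\dc(U,W)$ is the minimum of $\Lambda(\pi,\pi)$ over couplings. Let $\mathcal U=\{Ug:g\in[0,1]^X\}$ and $\mathcal W=\{Wg:g\in[0,1]^Y\}$. Let $\mathcal H$ consist of the functions $(\pm(u(x)-w(y)))_+$ with $u\in\mathcal U$ and $w\in\mathcal W$. This class does not depend on any coupling.

If $\pi$ is a coupling and $g:Z\to[0,1]$, then $\sum_{z'}D(z,z')g(z')\pi(z')=u(x)-w(y)$ for some $u\in\mathcal U$ and $w\in\mathcal W$, as one sees by conditioning $g$ on each coordinate. Hence $\Lambda(\nu,\pi)$ is the maximum of the integral $\nu(h)$ over a subset of $\mathcal H$ that depends only on $\pi$. It follows that
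\begin{equation}
\label{eq_compare}
-\max_{h\in\mathcal H}\big(\nu(h)-\pi(h)\big)\le\Lambda(\pi,\pi)-\Lambda(\nu,\pi)\le\max_{h\in\mathcal H}\big(\pi(h)-\nu(h)\big).
\end{equation}

\emph{A finite net.} Fix $\nu$, with first marginal $\nu_X$. Given $u=Ug\in\mathcal U$, draw $x_1,\dots,x_s$ independently from $\alpha$, keep $x_i$ with probability $g(x_i)$, and put $v=\frac1s\sum_{i\text{ kept}}U(\cdot,x_i)$. Then $\E|v(x)-u(x)|\le1/(2\sqrt s)$ for every $x$. So one of the at most $(k+1)^s$ possible functions $v$ is within $1/\sqrt s$ of $u$ in $L^1(\alpha+\nu_X)$. For each possible $v$, find a nearest point of $\mathcal U$ in this norm by linear programming. These points form a $(2/\sqrt s)$-net of $\mathcal U$. Treating $\mathcal W$ in the same way, we obtain a set $\mathcal N_\nu\subset\mathcal H$ of size at most $2(k+1)^{2s}$. It is a $(4/\sqrt s)$-net of $\mathcal H$ in $L^1(\pi+\nu)$ for all couplings $\pi$ simultaneously.

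\emph{The algorithm.} For each of the at most $k^{2s}$ measures $\nu=\frac1s\sum_{i\le s}\delta_{z_i}$ on $Z$, compute
\[
V(\nu)=\min_{\text{couplings }\pi}\Big[\Lambda(\nu,\pi)+\max_{h\in\mathcal N_\nu}\big(\pi(h)-\nu(h)\big)\Big],
\]
and output the smallest value. This is a linear program of size $(2k)^{O(s)}$, because
\[
\Lambda(\nu,\pi)=\max_{S\subset[s],\,\pm}\ \sum_{z}\pi(z)\Big(\pm\frac1s\sum_{i\in S}D(z_i,z)\Big)_+ .
\]
By~\eqref{eq_compare} and the net property, $V(\nu)\ge\dc(U,W)-4/\sqrt s$ for every $\nu$.

For the other direction, let $\pi$ be an optimal coupling, and draw $z_i=(x_i,y_i)$ independently from it. Let $\xi_i$ be independent uniform signs. Symmetrisation and the contraction inequality \citep[Theorem 4.12]{LT91} give
\[
\E\max_{h\in\mathcal H}|\pi(h)-\nu(h)|\le4\,\E\max_{u,w}\Big|\frac1s\sum_i\xi_i\big(u(x_i)-w(y_i)\big)\Big|\le\frac8{\sqrt s}.
\]
For the last step, note that $\max_u|\frac1s\sum_i\xi_iu(x_i)|\le\sum_x\alpha(x)|\frac1s\sum_i\xi_iU(x_i,x)|$, which has mean at most $1/\sqrt s$, and similarly for $w$. By~\eqref{eq_compare}, some $\nu$ has $V(\nu)\le\dc(U,W)+16/\sqrt s$.
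\end{proof}

\subsection*{Proof of Theorem~\ref{thm_test}}

On the event~\eqref{eq_conc}, the hypothesis of Claim~\ref{cl_reg} holds for $A=A_G/p$, and likewise for $G'$. The error bound follows from the two claims and the sampling lemma quoted after~\eqref{eq_conc}. For the last assertion, take $r=\lfloor\min\{\sqrt{np}/6,(\log n)^{a/4}\}\rfloor$. If $np<36$, the stated gap exceeds one, so $H_1$ is empty and one may always accept. \qed

\subsection*{Proof of Theorem~\ref{thm_minimax}}

We begin with a construction that is also used for the computational bounds. A \emph{labelled kernel} is a kernel $P$ on a finite space $\Omega$, together with a map $\ell:\Omega\to\{0,1\}^k$. If two labelled kernels $P,P'$ have the same label distribution, let $\dl(P,P')$ be the minimum of $\|P\ominus P'\|_\square$ over the couplings under which the two labels always agree.

\begin{claim}
\label{cl_label}
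Each labelled kernel $P$ with $|P|\le2$ determines a graphon $\Gamma(P)$ with $|\Omega|+O(k)$ steps, computable in time polynomial in $2^k$ and the size of $P$, such that the following hold.
\begin{enumerate}
\item[(a)] If the label distributions of $P,P'$ are at total variation distance at least $1/2$, then $\dc(\Gamma(P),\Gamma(P'))\ge c/\sqrt k$.
\item[(b)] If the label distributions are equal and $\|P\|_\op,\|P'\|_\op\le\kappa$, then
\[
0\le\dl(P,P')-1600\,\dc(\Gamma(P),\Gamma(P'))\le C\kappa\,(\kappa\sqrt k)^{1/2}.
\]
\end{enumerate}
\end{claim}

Fixing vertices through their degrees is a familiar device \citep{GG22,BGG26}. The point of the claim is that $2^k$ labels can be fixed at scale $k^{-1/2}$.

\begin{proof}[Proof of Claim~\ref{cl_label}]
Let $r=\lceil\sqrt{6k}\rceil$. The greedy Gilbert--Varshamov construction assigns to each label $\ell$ a word $(\mathsf c_j(\ell))_{j\in[r]^2}$ of signs, so that distinct words differ in at least $r^2/4$ places. Take four parts of mass $1/4$ each: $V_1=\Omega$, $V_2=[r]^2$ with the uniform measure, and single points $V_3,V_4$. Define the symmetric function $\Psi$ to be $P$ on $V_1\times V_1$, $\mathsf c_j(\ell(\omega))$ at $(\omega,j)\in V_1\times V_2$, $j_1/r$ on $V_2\times V_3$, $j_2/r$ on $V_2\times V_4$, and zero on the remaining blocks. Set
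\[
\Gamma(P)=\frac{a+b}{10}+\frac{\Psi}{100}\qquad\text{on }V_a\times V_b .
\]
Fix any coupling $\pi$, and write $D=\Gamma(P)\ominus\Gamma(P')$ and $\Delta=\|D\|_\io$. Thus $\E|Dg|\le\Delta$ whenever $|g|\le1$. Let $E_a$ be the event that both coupled points lie in part $a$. Let $E\subset E_1$ be the event that their labels also agree. We show that
\begin{equation}
\label{eq_rigid}
\pi(E)\ge1/4-Cr\Delta .
\end{equation}
We may assume that $1613\,r\Delta\le1/32$, since~\eqref{eq_rigid} is otherwise trivial.

Degrees in $V_a$ are within $0.01$ of $a/10+1/4$. Taking $g=1$ shows that the two parts differ with probability at most $13\Delta$. In particular, $\pi(E_a)\ge1/8$ for each $a$. Next take $g$ to be the indicator of $E_3$. At $(j,j')\in E_2$ we have $|Dg|\ge|j_1-j_1'|/(800r)$, and $E_4$ gives the same bound for the second coordinate. Hence $\pi(E_2\cap\{j\ne j'\})\le1600\,r\Delta$.

The masses $w_j=\pi\{(j,j)\}$ therefore satisfy $w_j\le1/(4r^2)$ and $\sum_jw_j\ge1/4-1/32$. On any set of at least $r^2/4$ indices they sum to at least $1/32$, so their squares sum to at least $(32r)^{-2}$. Let $g$ be independent random signs on the points $(j,j)$, and zero elsewhere. By Khintchine's inequality, the mean of $|Dg|$ over the signs is at least $c/r$ at every point of $E_1\setminus E$. So $\pi(E_1\setminus E)\le Cr\Delta$, and~\eqref{eq_rigid} follows.

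In case (a), every coupling has $\pi(E)\le1/8$, and so $\Delta\ge c/r$.

In case (b), extend a label-preserving coupling by the identity on $V_2,V_3,V_4$. Then $D$ vanishes outside $E_1\times E_1$, which gives the left inequality. It also shows that an optimal coupling $\pi$ has $\Delta\le\kappa$. By~\eqref{eq_rigid}, the measure $4\pi|_E$ has mass $1-\zeta$ with $\zeta\le C\kappa\sqrt k$. The two residual marginals have the same label distribution, so this measure can be completed to a label-preserving coupling $\tilde\pi$. Let $\varphi\in[0,1]$ be the density of $4\pi|_E$ under $\tilde\pi$, so that $\|1-\varphi\|_2\le\sqrt\zeta$. For $f,g$ with values in $[0,1]$, we get, under $\tilde\pi$,
\[
|\langle f,(P\ominus P')g\rangle|\le|\langle\varphi f,(P\ominus P')\varphi g\rangle|+4\kappa\sqrt\zeta\le1600\,\dc(\Gamma(P),\Gamma(P'))+4\kappa\sqrt\zeta .\qedhere
\]
\end{proof}

We now prove the theorem. For the upper bound, compare $\dc(A_G/p,A_{G'}/p)$ with $(\epsilon+\rho)/2$ and use Lemma~\ref{lem_conc}. For the lower bounds we fix $Q'$. Under the null $Q=Q'$, and under the alternative $Q$ is random. The risk is at least one minus the total variation distance between the two resulting laws of $G$.

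First let $\mu(Q')$ be the constant $1/2$. Let the alternative have edge probabilities $p(1/2+\gamma\xi_i\xi_j)$, where the $\xi_i$ are independent uniform signs and $\gamma=1/(4\sqrt{np})$. This is a graphon model, and also a mixture of $\IER$ models. In either case the parameters are at distance at least $\gamma/4-2/n$. With $\lambda=2p\gamma^2/(1-p/2)\le1/(4n)$, the second moment of the likelihood ratio is
\[
\E\prod_{i<j}(1+\lambda\xi_i\xi_j)\le\E\exp\Big(\frac\lambda2\Big(\sum_i\xi_i\Big)^2\Big)\le(1-\lambda n)^{-1/2}\le\sqrt{4/3}.
\]
So the total variation distance is below $1/4$.

For the logarithmic term, let $k=\lceil4\log n\rceil$. Let $\mu(Q')=\Gamma(0)$ be built on the uniform space $\{0,1\}^k$, with each point as its own label. Let $\mu(Q)=\Gamma(0)$ be built on the uniform space $[n^3]$, with independent uniform labels. By Claim~\ref{cl_label}(a), these graphons are at distance at least $c/\sqrt k$ for every choice of the labels. The two random graphs can be coupled to agree unless a point of $[n^3]$ is sampled twice, which has probability at most $1/n$. \qed

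\subsection*{Proof of Theorem~\ref{thm_red}}

We pass through an intermediate optimisation problem. Let $N$ be a power of four, and give $\mathbb G=\mathbb F_2^{\log N}$ the uniform measure. The Walsh--Hadamard transform $Hf(l)=N^{-1/2}\sum_i(-1)^{i\cdot l}f(i)$ is a self-adjoint isometry of $L^2(\mathbb G)$. A \emph{parity} on $\{\pm1\}^d$ is plus or minus a product of coordinates, possibly empty. Writing $xy$ for the coordinatewise product, every parity satisfies $\chi(x)\chi(y)\chi(\mathbf1)=\chi(xy)$.

A \emph{game} has two teams of players, each indexed by $\mathbb G$, and $K$ channels. Channel $k$ has an offset $o_k\in[-1,1]$ and a parity $\chi_{q,k}$ for each player $q$. A \emph{strategy} gives each player a random vector $a_q\in\{\pm1\}^d$. Put $t_k(q)=\E\chi_{q,k}(a_q)$, and let $t_k^1,t_k^2$ be the restrictions of $t_k$ to the two teams. Define
\[
\Phi_k=\langle Ht_k^1,t_k^2\rangle\in[-1,1],\qquad\val=\min_{\text{strategies}}\ \max_{k}\ (o_k-\Phi_k).
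\]
The form $\Phi_k$ is the forrelation of \citet{Aar10}. We use it because the entries of $H$ are as small as an isometry allows.

\begin{claim}
\label{cl_game}
There is an absolute constant $\gamma>0$ with the following property. From a formula with $m$ clauses one can compute, in time $2^{O(N)}$, a list of games with a common $N=m^{1/2+o(1)}$ and with $d,K=O(N)$. If the formula is satisfiable, some game has $\val\le0$. Otherwise all have $\val\ge\gamma$.
\end{claim}

Given such a game and a small rational $\beta>0$, we define two labelled kernels $R,R'$. They live on $\Omega=\Omega_0\sqcup\Omega_1$, where each part has mass $1/2$ and is uniform. Let $I=[K]\times\{\pm1\}$.
\begin{itemize}
\item $\Omega_0=\{\pm1\}^I$, and each point $z$ is its own label.
\item $\Omega_1$ consists of the tuples $\omega=(\theta,q,u,v,x)$, where $\theta$ is a sign, $q$ is a player, $u,v\in\{\pm1\}^K$ and $x\in\{\pm1\}^d$. The label is $(\theta,q,u,v)$.
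\end{itemize}
Labels have $O(N)$ bits, and only $x$ is left free. For $i=(k,s)\in I$, put
\[
F_i^1(\omega)=\theta\big(su_k+v_k\chi_{q,k}(x)\big),\qquad F_i^2(\omega)=\theta\,su_kv_k\,\chi_{q,k}(x)\chi_{q,k}(\mathbf1).
\]
Let $J(q,q')=8\sqrt N(-1)^{q\cdot q'}$ for players in different teams, and $J=0$ within a team. Under the uniform measure on the players, $\|J\|_\op=4$ and $\langle t_k,Jt_k\rangle=4\Phi_k$. For $z,z'\in\Omega_0$ and $\omega,\omega'\in\Omega_1$, set
\begin{align*}
R(z,z')&=\sum_{i=(k,s)}(1+\beta^5o_k)z_iz_i', & R(\omega,z)&=\beta^4\sum_iF^1_i(\omega)z_i,\\
R(\omega,\omega')&=-\beta^5\theta\theta'J(q,q'), & R'(\omega,z)&=-\beta^4\sum_iF^2_i(\omega)z_i .
\end{align*}
Both kernels are symmetric, and $R'$ vanishes within each part. In the next two claims, the implied constants do not depend on $\beta$ or on the game.

\begin{claim}
\label{cl_value}
For small $\beta$, we have $16\,\dl(R,R')=1+3\beta^4+\beta^5\val+O(\beta^6)$.
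\end{claim}

\begin{claim}
\label{cl_bound}
Let $\lambda=\beta^{12}/\sqrt N$ with $\beta$ small. Then $\|R\|_\op,\|R'\|_\op=O(1)$, and in time $2^{O(N)}$ one can compute kernels $P,P'$ on $\Omega$, bounded by $2$, with $\|P-\lambda R\|_\op+\|P'-\lambda R'\|_\op=O(\lambda\beta^{24})$.
\end{claim}

Under every coupling, the cut norms of $P\ominus P'$ and $\lambda(R\ominus R')$ differ by $O(\lambda\beta^{24})$. We apply Claim~\ref{cl_label}(b) with $\kappa=O(\lambda)$ and labels of length $O(N)$, so that its error term is $O(\lambda\beta^6)$. This gives
\[
\dc(\Gamma(P),\Gamma(P'))=\frac{\beta^{12}}{25600\sqrt N}\Big(1+3\beta^4+\beta^5\val+O(\beta^6)\Big).
\]
Fix $\beta$ so small that the term $O(\beta^6)$ is at most $\gamma\beta^5/3$ in absolute value. The theorem then follows from Claim~\ref{cl_game}, with $c_j=\beta^{12}(1+3\beta^4+j\gamma\beta^5/3)/25600$. It remains to prove the three claims.

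\begin{proof}[Proof of Claim~\ref{cl_game}]
We use the quasi-linear PCP theorem of \citet{Din07}, followed by the linear-size reductions of \citet{PY91}. In polynomial time, they turn the formula into a graph of bounded degree with $m_1=m^{1+o(1)}$ edges and no isolated vertices, together with a number $\vartheta$. The maximum cut is at least $\vartheta$ if the formula is satisfiable, and at most $\vartheta-cm_1$ otherwise.

\emph{Step 1: a square array.} This step is a form of the birthday repetition of \citet{AIM14}; see also \citet{Gol26}. Split the vertices into $O(\sqrt{m_1})$ independent sets of size $O(\sqrt{m_1})$, called rows. Greedily assign the edges to $O(\sqrt{m_1})$ columns, so that edges meeting a common row get different columns. Choose $N=\Theta(\sqrt{m_1})$ large enough to index both rows and columns by $\mathbb G$. Every incidence between a vertex and an edge now has its own cell $(i,j)$.

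Attach a sign variable to each vertex and each edge, and orient the edges arbitrarily. In the cell of an incidence, let $B_{ij}$ be the sign of the edge. Let $A_{ij}$ be the sign of the vertex, negated if the vertex is the head. In all other cells let $A_{ij}=B_{ij}=1$. With the best choice of its sign, an edge contributes $2$ to $\sum A_{ij}B_{ij}$ if it is cut, and $0$ otherwise. Put
\[
V=\E_{i,j}A_{ij}B_{ij},\qquad V_0=1-2(m_1-\vartheta)/N^2 .
\]
Then $\max V\ge V_0$ in the satisfiable case, and $\max V\le V_0-\gamma_1$ otherwise, where $\gamma_1>0$ is absolute.

Player $i$ of the first team holds the signs of the vertices in row $i$ and of the edges in column $i$. So $A_{ij}$ is a parity of player $i$, and $B_{ij}$ is a parity of player $j$. For a random strategy we replace $A_{ij},B_{ij}$ by their means. As $V$ is multilinear in the signs, this does not increase $\max V$.

\emph{Step 2: passing to the transform.} Fix $\xi\in\{\pm1\}^{\mathbb G}$. For $v\in\mathbb G$, let $\psi_v(l)=(-1)^{v\cdot l}$ and
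\[
f_v(i)=\xi_iA_{i,i+v},\qquad g_v(j)=\xi_{j+v}B_{j+v,j},\qquad h_v=Hf_v+\psi_vHg_v .
\]
Then $h_v$ is the transform of $i\mapsto\xi_i(A_{i,i+v}+B_{i,i+v})$. Hence $\E_v\|h_v\|_2^2\le2+2V$, with equality for deterministic strategies. Moreover, for a fixed strategy and uniform $\xi$, we have $\E_\xi\,h_v(l)^4\le3\cdot2^4=48$.

The second team serves to express $h_v^2$ as a maximum of linear terms. Fix an integer $L$ with $49/L^2\le\gamma_1$, and let $\mathcal T=\{\pm(j-\frac12)/L:j\in[L^2]\}$. Pairing $\tau$ with $-\tau$ gives
\[
\phi(h):=\frac1L\sum_{\tau\in\mathcal T}\big(|h-\tau|-|\tau|\big)=h^2-\min_{j\in\{0,\dots,L^2\}}\big(|h|-j/L\big)^2 .
\]
In particular, $h^2-(\frac14+h^4)/L^2\le\phi(h)\le h^2$. Player $l$ of the second team holds one sign for each pair $(v,\tau)$, with mean $y_{v,\tau}(l)$. Consider
\[
\Sigma=\E_v\,\frac1L\sum_{\tau\in\mathcal T}\big(\langle y_{v,\tau},h_v-\tau\rangle-|\tau|\big).
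\]
Its maximum over the second team is $\E_{v,l}\,\phi(h_v(l))$. In the satisfiable case, some $\xi$ and some strategy therefore give $\Sigma\ge2+2V_0-\gamma_1$. In the other case, we always have $\Sigma\le2+2V_0-2\gamma_1$.

Split $i\in\mathbb G$ into two halves $(i',i'')$, and let $w(i)=(-1)^{i'\cdot i''}$. A direct calculation gives $Hw=w$. Thus, with $y=y_{v,\tau}$,
\[
\langle y,h_v-\tau\rangle=\langle Hf_v,y\rangle+\langle Hg_v,\psi_vy\rangle+|\tau|\,\langle Hw,-\sgn(\tau)\,wy\rangle .
\]
Each of the three inner products is $\Phi_k$ for a channel, and this defines $K=6L^2N$ channels. Apart from an additive constant, $\Sigma$ is a combination of the $\Phi_k$ with positive weights whose sum is an absolute constant. After normalising, we obtain a probability vector $(\varpi_k)$, a known threshold $\Sigma_0$, and an absolute constant $\gamma$ with $1/\gamma$ an integer, for which the following holds. In the satisfiable case, $\sum_k\varpi_k\Phi_k\ge\Sigma_0$ for some $\xi$ and some strategy. Otherwise, $\sum_k\varpi_k\Phi_k\le\Sigma_0-2\gamma$ always.

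\emph{Step 3: offsets.} List one game for each $\xi$ and each $o\in(\gamma\mathbb Z\cap[-1,1])^K$ with $\sum_k\varpi_ko_k\ge\Sigma_0-\gamma$. There are $2^{O(N)}$ of them. In the satisfiable case, rounding down the values $\Phi_k$ of a good strategy gives a listed game with $\val\le0$. In the other case, $\max_k(o_k-\Phi_k)\ge\sum_k\varpi_k(o_k-\Phi_k)\ge\gamma$ for every listed game and every strategy.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl_value}]
A label-preserving coupling is the identity on $\Omega_0$. On the other part, it is the law of a tuple $(\theta,q,u,v,x,y)$ that is uniform when either $x$ or $y$ is omitted. It defines a strategy, in which $a_q$ has the law of $xy$ given $q$. Write
\[
F_i=F_i^1(\theta,q,u,v,x)+F_i^2(\theta,q,u,v,y)=\theta(Y_1+Y_2+Y_3),
\]
where, for $i=(k,s)$,
\[
Y_1=su_k,\qquad Y_2=v_k\chi_{q,k}(x),\qquad Y_3=su_kv_k\chi_{q,k}(y)\chi_{q,k}(\mathbf1).
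\]
For fixed $s$, each of these three families is orthonormal as $k$ varies. So, with $|\cdot|$ the Euclidean norm,
\begin{equation}
\label{eq_bessel}
\Big\|\sum_ib_iF_i\Big\|_2\le3\sqrt2\,|b|\le5|b|\qquad(b\in\mathbb R^I).
\end{equation}
Here and in the rest of this proof, expectations are conditional on the relevant part of the space.

Take $f,g$ with values in $[-1,1]$ on the coupled space. On $\Omega_0$, put $\hat f_i=\E[fz_i]$. On the other part, put $\bar f(q)=\E[\theta f\mid q]$. Define $\hat g$ and $\bar g$ in the same way. Then $4\langle f,(R\ominus R')g\rangle$ equals
\begin{equation}
\label{eq_energy}
\mathcal E(f,g)=\sum_{i=(k,s)}(1+\beta^5o_k)\hat f_i\hat g_i+\beta^4\sum_i\big(\hat g_i\E[fF_i]+\hat f_i\E[gF_i]\big)-\beta^5\langle\bar f,J\bar g\rangle .
\end{equation}
All rows of $R\ominus R'$ have mean zero, so $16\|R\ominus R'\|_\square=\max_{f,g}\mathcal E(f,g)$.

For any three signs,
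\begin{align*}
|Y_1+Y_2+Y_3|&=\tfrac12(3+Y_1Y_2+Y_1Y_3+Y_2Y_3),\\
\sgn(Y_1+Y_2+Y_3)&=\tfrac12(Y_1+Y_2+Y_3-Y_1Y_2Y_3).
\end{align*}
None of $Y_1,Y_2,Y_3,Y_1Y_2,Y_1Y_3$ involves both $x$ and $y$, and each has mean zero given $q$. Also $Y_2Y_3=su_k\chi_{q,k}(xy)$ and $Y_1Y_2Y_3=\chi_{q,k}(xy)$. With $e_k=\E[u_k\chi_{q,k}(xy)]$, we obtain
\begin{equation}
\label{eq_read}
\E|F_i|=\frac{3+se_k}2,\qquad\E[\theta\sgn F_i\mid q]=-\frac{t_k(q)}2 .
\end{equation}

\emph{Lower bound.} Fix a channel $k$, choose $s$ with $se_k\ge0$, and let $i=(k,s)$. Take $f=g$ equal to $z_i$ on $\Omega_0$ and to $\sgn F_i$ on the other part. By~\eqref{eq_energy} and~\eqref{eq_read},
\[
\mathcal E(f,g)\ge1+3\beta^4+\beta^5(o_k-\Phi_k).
\]
Hence $\max\mathcal E\ge1+3\beta^4+\beta^5\val\ge1$ for every label-preserving coupling.

\emph{Upper bound.} Take an optimal strategy, and couple $y=xa_q$, where $a_q$ is independent of $(\theta,u,v,x)$ given $q$. Then $y$ is uniform given the label, and $e_k=0$ for all $k$. Let $f,g$ be $\pm1$-valued maximisers of $\mathcal E$. We have $|\hat f|,|\hat g|\le1$. By~\eqref{eq_bessel},
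\[
1\le\mathcal E(f,g)\le\hat f\cdot\hat g+\beta^5+10\beta^4+4\beta^5\le\hat f\cdot\hat g+15\beta^4 .
\]
Thus $|\hat f|^2\ge1-30\beta^4$ and $|\hat f-\hat g|^2\le30\beta^4$. The theorem of \citet{FKN02} states that a $\pm1$-valued function on the cube with $\sum_i\hat f_i^2\ge1-\zeta$ is within $C\sqrt\zeta$ in $L^2$ of some function $\pm z_i$. After negating both $f$ and $g$ if necessary, we conclude that $\hat f$ and $\hat g$ are within $O(\beta^2)$ of the same coordinate vector, with index $i=(k,s)$. We bound $\hat f\cdot\hat g$ by one, and use~\eqref{eq_bessel} for the other terms, to get
\[
\mathcal E(f,g)\le1+\beta^5o_k+\beta^4\,\E[(f+g)F_i]-\beta^5\langle\bar f,J\bar g\rangle+O(\beta^6).
\]
Let $d_f=\|f-\sgn F_i\|_2$ on the second part, and define $d_g$ likewise. Since $|F_i|\ge1$ and $\|J\|_\op=4$, equation~\eqref{eq_read} gives
\[
\E[(f+g)F_i]\le3-\tfrac12(d_f^2+d_g^2),\qquad\langle\bar f,J\bar g\rangle\ge\Phi_k-4(d_f+d_g).
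\]
Finally, $4\beta d_f-d_f^2/2\le8\beta^2$, and the same holds for $d_g$. Therefore
\[
\mathcal E(f,g)\le1+3\beta^4+\beta^5(o_k-\Phi_k)+O(\beta^6),
\]
and $o_k-\Phi_k\le\val$ by the choice of strategy.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl_bound}]
We treat $R$, the argument for $R'$ being the same. On $\Omega\times\Omega_0$ we have $R(\omega,z)=\sum_i\varphi_i(\omega)z_i$, where $|\varphi_i|\le2$. The orthonormality used for~\eqref{eq_bessel} gives $\|\sum_ib_i\varphi_i\|_2\le3|b|$. Together with $\|J\|_\op=4$, this shows that $\|R\|_\op=O(1)$.

Set $P=\lambda R$ on $\Omega_1\times\Omega_1$, where this is at most $8\beta^{17}$ in absolute value. On $\Omega\times\Omega_0$, use the Riesz product
\[
P(\omega,z)=P(z,\omega)=\operatorname{Im}\prod_{i\in I}\big(1+\sqrt{-1}\,\lambda\varphi_i(\omega)z_i\big).
\]
It is rational, and symmetric on $\Omega_0\times\Omega_0$. Since $K\lambda^2=O(\beta^{24})$, its absolute value is at most $(1+4\lambda^2)^K\le2$. On this block,
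\[
P-\lambda R=\sum_{|S|\ge3\text{ odd}}\pm\lambda^{|S|}\varphi^S(\omega)z^S,
\]
where a superscript $S\subset I$ denotes a product over $S$. By duality, $\sum_i\langle g,\varphi_i\rangle^2\le9\|g\|_2^2$ for every $g$. Hence, if $\|f\|_2=1$,
\[
\sum_{|S|=j}\langle f,\varphi^S\rangle^2\le\frac1j\sum_{|S|=j-1}\sum_i\langle f\varphi^S,\varphi_i\rangle^2\le\frac9j\binom{2K}{j-1}4^{j-1}\le\frac{9(8K)^{j-1}}{j!}.
\]
The functions $z^S$ are orthonormal. So the squared operator norm of the block is at most $9\lambda^2\sum_{j\ge3}(8K\lambda^2)^{j-1}/j!=O(\lambda^2\beta^{48})$, as required.
\end{proof}

\subsection*{Proof of Corollary~\ref{cor_dist}}

We first show that a graphon $W$ with $k$ steps can be approximated to within $\eta$ by a simple graph, in time polynomial in $1/\eta$ and the size of $W$. Rounding the masses of the steps gives an $n_0\times n_0$ matrix $M$, with zero diagonal, such that
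\begin{equation}
\label{eq_round}
\dc(M,W)=O(k/n_0).
\end{equation}
For a prime $q$, join distinct vertices $(i,x),(j,y)\in[n_0]\times\mathbb Z_q$ if $(xy\bmod q)<qM_{ij}$. The non-constant Fourier coefficients of an interval in $\mathbb Z_q$ have absolute sum $O(\log q)$. For each non-trivial character $\psi$ of $\mathbb Z_q$, the function $\psi(xy)$ has operator norm $q^{-1/2}$. Block by block, it follows that the graph is within $O(q^{-1/2}\log q)$ of $M$. It suffices to take $n_0\asymp k/\eta$ and $q\asymp\eta^{-3}$.

Apply this to each graphon from Theorem~\ref{thm_red}, with $\eta=(c_2-c_1)/(7\sqrt N)$, and run the assumed algorithm with accuracy $\eta$ on each pair. The total error is at most $3\eta$, so we decide the formula in time $2^{O(N+N^{a/2})}=2^{m^{a/4+o(1)}}$. \qed

\subsection*{Proof of Corollary~\ref{cor_test}}

Take $\epsilon=(2c_1+c_2)/(3\sqrt N)$, $\rho=(c_1+2c_2)/(3\sqrt N)$ and $\log n=\lceil C'N^{1/(2b)}\rceil$. For a large constant $C'$, we have $\rho-\epsilon\ge(\log n)^{-b}$. For the $\Gr$ class, use each pair from Theorem~\ref{thm_red} as the two parameters. For the $\IER$ class, first apply~\eqref{eq_round} with $n_0=n$. The error is $o(N^{-1/2})$, because $\log n\ge C'N$.

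If the formula is satisfiable, some pair satisfies $H_0$. Otherwise all pairs satisfy $H_1$. For each pair, sample the two graphs and run the test, repeat this $O(N)$ times independently, and take the majority. By a union bound, with probability at least $2/3$ the majority is correct for every pair that satisfies one of the hypotheses. Declare the formula satisfiable if $H_0$ is accepted for some pair. The running time is $2^{O(N^{a/(2b)})}=2^{m^{a/(4b)+o(1)}}$. \qed

\subsection*{Proof of Theorem~\ref{thm_ratio}}

We compare a linear system with its homogeneous version, as \citet{OWWZ14} do for robust graph isomorphism. Fix a small $\zeta>0$. \citet{MR10} reduce 3SAT in polynomial time to $m^{1+o(1)}$ parity equations on three signs each. At least a fraction $1-\zeta$ of them can be satisfied if the formula is satisfiable, and at most $1/2+\zeta$ otherwise. Give each occurrence of a variable its own copy, and join the copies by equalities along an expander \citep{PY91}. This preserves the least number of violated equations. We obtain $M=m^{1+o(1)}$ variables, each in $O(1)$ equations. The least number of violations is at most $\zeta M$ in the satisfiable case, and at least $M/10$ otherwise.

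Let $1\le k=o(M)$. Split the equations into $\Theta(M/k)$ batches, each with at most $k$ equations on disjoint variables. Let $S_q$ be the set of variables in batch $q$. Define $P$ on a space with two parts of equal mass. The first is $[M]\times\{\pm1\}$, uniform, where $(j,\theta)$ has label $j$. A point $(q,u,x)$ of the second consists of a uniform batch $q$, a uniform $u\in\{\pm1\}^{S_q}$ and an independent uniform solution $x$ of the batch. Its label is $(q,u)$. Let $P$ vanish within each part, and put
\[
P\big((q,u,x),(j,\theta)\big)=\theta u_jx_j\quad\text{if }j\in S_q,
\]
and zero otherwise. Define $P'$ in the same way, with all right-hand sides of the equations replaced by $+1$. The signs $u_j$ are orthonormal, and each $j$ belongs to a fraction $O(k/M)$ of the batches. So both operator norms are at most some $\kappa=O(\sqrt k/M)$.

For an assignment $s$, let $v_q$ be the number of equations that it violates in batch $q$. Changing $v_q$ signs turns $s$ into a solution $s^q$ of this batch. Couple $(j,\theta)$ with $(j,s_j\theta)$, and $(q,u,x)$ with $(q,u,xs^q)$. The difference kernel is then $\theta u_jx_j(1-s_js_j^q)$ for $j\in S_q$. Averaging over $u$ bounds its cut norm by $(C/M)\,\E_q\sqrt{v_q}$. In the satisfiable case, this gives $\dl(P,P')\le C\sqrt{\zeta k}/M$.

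Conversely, take any label-preserving coupling. For each $j$, some pair $((j,\theta),(j,\theta'))$ has mass at least $1/(8M)$. Choose one, and put $s_j=\theta\theta'$. If $(q,u,x)$ is coupled with $(q,u,y)$, then $xy$ solves batch $q$, and so differs from $s$ in at least $v_q$ places. The corresponding row of $P\ominus P'$ equals $\pm2$ at these chosen pairs. Put random signs on the chosen pairs, and use Khintchine's inequality and $v_q\le k$. In the unsatisfiable case, we get
\[
\|P\ominus P'\|_\square\ge\frac cM\,\E_q\sqrt{v_q}\ge\frac c{M\sqrt k}\,\E_qv_q\ge\frac{c\sqrt k}M .
\]

Labels have $O(k+\log M)$ bits, so the error in Claim~\ref{cl_label}(b) is $o(\sqrt k/M)$. Thus $\Gamma(P)$ and $\Gamma(P')$ are constructed in time $2^{O(k)}\poly(M)$, and their distance is at most $C\sqrt{\zeta k}/M$ or at least $c\sqrt k/M$ in the two cases. Choose $\zeta$ so that the ratio exceeds $2R^2$. For (i), take $k=1$, and pass to simple graphs as in the proof of Corollary~\ref{cor_dist}. For (ii), take $k=\lceil M^{2/(2b+1)}\rceil$, so that $\sqrt k/M\asymp k^{-b}$, and let $\log n=C'k$ for a large integer $C'$. Sampling as in the proof of Corollary~\ref{cor_test} decides the formula in time $2^{O(k)}$. This contradicts Assumption~\ref{assum}, since $2/(2b+1)<1$. \qed

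\section{Discussion}
\label{sec_disc}

Two networks can be compared in polynomial time without selecting a feature in advance and without a vertex correspondence. The accuracy of such a comparison behaves as follows.
\begin{itemize}
\item For $np=O(\sqrt{\log n})$, it is limited by edge noise, and a polynomial-time test is minimax optimal.
\item For $np\ge(\log n)^{1/2+\Omega(1)}$, it is limited by computation. Under Assumption~\ref{assum}, the polynomial-time gap stays at $(\log n)^{-1/4+o(1)}$, however dense the graphs are.
\item The barrier comes from the alignment of the graphs. Claim~\ref{cl_reg} estimates a single model at the rate $\sigma(Q)$ in polynomial time.
\end{itemize}
Two questions are left open.
\begin{itemize}
\item \textbf{The exact null hypothesis.} The test and the minimax bounds cover $\epsilon=0$, but the computational lower bounds use $\epsilon>0$. We do not know the polynomial-time rate for $\epsilon=0$. For a large fixed ratio $\rho/\epsilon$, our results place the exponent of $1/\log n$ for dense graphs between $1/4$ and $1/2$.
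\item \textbf{Structured models.} The hard instances have $2^{O(\sqrt{\log n})}$ blocks when the test runs in polynomial time, so a moderate bound on the number of blocks does not remove the barrier. It would be useful to find natural conditions on real networks under which the cut distance can be computed faster.
\end{itemize}

\end{document}
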